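\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dd}{\mathrm d}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}

\title{Exact optimality of singular subspaces and a comparison principle for the matrix denoising model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the leading singular subspaces of $Y=S+X$, where $S$ is an arbitrary deterministic $M\times n$ matrix and $X$ is Gaussian noise. We prove that the span of the first $r$ singular vectors of $Y$ is an exactly minimax estimator of its counterpart in $S$, in every finite dimension and over every orthogonally invariant class of signals. This holds for the squared $\sin\Theta$ distance and for the excess reconstruction error. It also holds for principal component analysis of a Gaussian sample with arbitrary covariance. We then prove a comparison principle: widening the gaps between consecutive singular values of $S$ can only increase the expected overlap of the two subspaces. Hence, among signals of any rank whose $r$-th gap is at least $\delta$, the worst has $r$ singular values equal to $\delta$ and all others zero. This gives the best possible mean square form of Wedin's theorem for Gaussian noise. It also makes the overlap formula of the spiked model an asymptotic lower bound for all signals, even under non-Gaussian noise. As applications we obtain a finite-sample confidence bound for spectral gaps and the monotonicity of the power of all monotone MANOVA tests.
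\end{abstract}

\section{Introduction}

Let $Y$ be a real $M\times n$ matrix of the form
\begin{equation}\label{model1}
Y=S+X,
\end{equation}
where the signal $S$ is deterministic and the noise $X$ has i.i.d.\ $\mathcal N(0,1/n)$ entries. Other noise distributions appear only in Theorem \ref{thm:general}. The value $1/n$ of the variance is convenient for asymptotics, and the exact results hold for any variance by scaling. We place no restriction on $M$, on $n$, or on the rank and size of $S$. Put $m=M\wedge n$, $y=M/n$ and $[m]=\{1,\dots,m\}$, and write the singular value decompositions as
\[
S=\sum_{k=1}^m d_k\mathbf u_k\mathbf v_k^*,\qquad Y=\sum_{k=1}^m\wh d_k\wh{\mathbf u}_k\wh{\mathbf v}_k^*,
\]
with singular values in nonincreasing order. With the convention $d_{m+1}=\wh d_{m+1}=0$, the \emph{gaps} and the leading right singular projections are
\[
g_k=d_k-d_{k+1},\qquad \wh g_k=\wh d_k-\wh d_{k+1},\qquad
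P_p=\sum_{k\le p}\mathbf v_k\mathbf v_k^*,\qquad \wh P_p=\sum_{k\le p}\wh{\mathbf v}_k\wh{\mathbf v}_k^*.
\]
Left singular subspaces are covered by transposition.

Alongside \eqref{model1} we treat the covariance model, in which
\begin{equation}\label{model2}
\text{the rows of $Y$ are i.i.d. }\mathcal N(0,\Sigma).
\end{equation}
Here $\Sigma$ is positive definite with eigenvalues $\lambda_1\ge\dots\ge\lambda_n$, and $P_p$ projects onto its first $p$ eigenvectors. In this model $\wh P_p$ is the output of ordinary principal component analysis (PCA).

Fix $r\in[m]$ with $r<n$. An \emph{estimator} is a measurable function $\wt P$ of $Y$ whose values are orthogonal projections of rank $r$. We set $\Gamma=S^*S$ in \eqref{model1} and $\Gamma=\Sigma$ in \eqref{model2}, and consider the two standard losses
\begin{equation}\label{losses}
L(\wt P)=r-\Tr P_r\wt P=\tfrac12\|\wt P-P_r\|_F^2,\qquad \mathcal E(\wt P)=\Tr\Gamma(P_r-\wt P).
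\end{equation}
The first is the sum of the squared sines of the principal angles. The second is the excess reconstruction error.

Bao, Ding and Wang \cite{BDW} found the limiting law of $R=r-L(\wh P_r)$ when $S$ has fixed rank $r$ and well separated supercritical singular values, with a view to inference on $P_r$. Two questions underlie any such use of $\wh P_r$. Can another estimator do better? And what does the spiked model say about a signal that is not of low rank? We answer both for the expected loss, with no asymptotics and no unspecified constants. No estimator improves on $\wh P_r$ over any class of parameters defined by spectral conditions (Theorem \ref{thm:opt}). Among all signals with a given $r$-th gap, the spiked model with equal spikes is the worst case (Theorem \ref{thm:comp} and Corollary \ref{cor:worst}).

\subsection{On the perturbation of singular subspaces}

The theorems of Davis and Kahan \cite{DK} and Wedin \cite{Wedin} bound $L(\wh P_r)$ by a constant times $r\|X\|^2/g_r^2$. They apply to every signal, but make no use of the randomness of $X$. Sharper bounds for random noise were obtained for low-rank signals, for example by Cai and Zhang \cite{CZ} and by O'Rourke, Vu and Wang \cite{OVW}.

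Precise results come from random matrix theory. For fixed rank, the overlap undergoes the transition discovered for eigenvalues by Baik, Ben Arous and P\'ech\'e \cite{BBP}, and its limit is computed in \cite{BGN,Ding}. Fluctuations of subspace distances are studied in \cite{BDW,Xia,HHY}. Recent work also treats critical deformations \cite{BWZ} and a growing number of spikes \cite{Shm}. Each of these results concerns a particular regime of signals. The comparison principle proved here relates different signals at a fixed dimension. It therefore carries any upper bound on the risk under equal spikes over to all signals with the same gap.

\subsection{On the optimality of principal components}

PCA is known to attain the minimax rate, up to a constant factor, on a number of classes; see Cai, Ma and Wu \cite{CMW}, Vu and Lei \cite{VL}, and \cite{CZ}. For more general spectra, Rei\ss{} and Wahl \cite{RW} give upper bounds and Wahl \cite{Wahl} gives lower bounds based on invariance, again up to constants.

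On the Bayesian side, the optimal estimator under $L$ is the leading eigenspace of the posterior mean of $P_r$. When all spikes are equal and the prior is uniform, this eigenspace is known to be the sample one; see Besson, Dobigeon and Tourneret \cite{BDT}. In that case the likelihood depends on the parameter through $P_r$ alone. For a general spectrum, symmetry still shows that the posterior mean is diagonal in the sample singular basis, but it does not tell us which diagonal entries are the largest. We prove that they are always in decreasing order. To our knowledge, neither this fact nor the exact minimaxity that follows from it has been established for general spectra.

\subsection{Organization}

Section \ref{sec:main} contains the main results and an outline of the method, and Section \ref{sec:appl} gives two statistical applications. Section \ref{sec:tools} represents the overlaps through a linear differential equation with random coefficients. The main results are proved in Sections \ref{sec:opt}--\ref{sec:general}, and the applications in Section \ref{sec:applproof}.

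\section{Main results and methodology}\label{sec:main}

\subsection{Main results}

Orthogonal matrices act on the parameter by $S\mapsto O_1SO_2^*$ in \eqref{model1} and by $\Sigma\mapsto O_2\Sigma O_2^*$ in \eqref{model2}. The \emph{orbit} of a parameter consists of all parameters with the same spectrum, and it carries a unique invariant probability measure. A class of parameters is \emph{invariant} if it is a union of orbits. Whenever the loss $L$ is used, we assume that the $r$-th and $(r+1)$-th eigenvalues of $\Gamma$ differ, so that $P_r$ is well defined.

\begin{thm}[Exact optimality]\label{thm:opt}
Consider either model \eqref{model1} or \eqref{model2}, and let $\ell$ be either loss in \eqref{losses}. For every parameter $\theta$ and every estimator $\wt P$,
\begin{equation}\label{orbit}
\int_{\mathrm{orbit}(\theta)}\E_{\theta'}\,\ell(\wt P)\,\dd\theta'\ \ge\ \E_\theta\,\ell(\wh P_r).
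\end{equation}
Consequently, for every invariant class $\Theta$,
\begin{equation}\label{minimax}
\inf_{\wt P}\ \sup_{\theta\in\Theta}\E_\theta\,\ell(\wt P)=\sup_{\theta\in\Theta}\E_\theta\,\ell(\wh P_r).
\end{equation}
\end{thm}

\begin{rem}
In \eqref{orbit} the estimator may depend on the entire spectrum of $\theta$ and on the noise level. Thus knowing these quantities is of no help. An orthogonally equivariant estimator has constant risk on orbits, so $\wh P_r$ has the smallest risk among such estimators at every single parameter. Classes defined by rank, eigengaps, effective rank or eigenvalue decay are all invariant. Classes defined by sparsity are not.
\end{rem}

The next theorem describes how the risk depends on the signal. We say that a random vector $\xi$ is \emph{stochastically larger} than $\xi'$ if $\E F(\xi)\ge\E F(\xi')$ for all bounded measurable $F$ that are nondecreasing in each coordinate.

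\begin{thm}[Comparison principle]\label{thm:comp}
Let $M,n\ge1$, and let $S,S'$ be two signals in \eqref{model1} such that $g_k(S)\ge g_k(S')$ for all $k\in[m]$.
\begin{enumerate}
\item[(i)] For all $p,q\in[m]$, we have $\E_S\Tr P_p\wh P_q\ge\E_{S'}\Tr P_p\wh P_q$.
\item[(ii)] Let $I=[m]$ if $M\ne n$, and $I=[m-1]$ if $M=n$. The vector $(\wh g_k)_{k\in I}$ is stochastically larger under $S$ than under $S'$.
\end{enumerate}
\end{thm}

If $g_p=0$, then $P_p$ depends on the choice of singular vectors, but the expectation in (i) does not.

For $\delta>0$, let $\mathcal S(\delta)$ be the class of all $M\times n$ signals with $g_r\ge\delta$. Let $S_\delta$ be a signal with singular values $d_1=\dots=d_r=\delta$ and $d_{r+1}=0$, and define
\[
\rho_r(\delta)=\E_{S_\delta}L(\wh P_r).
\]

\begin{cor}[Least favorable spectra]\label{cor:worst}
\leavevmode
\begin{enumerate}
\item[(i)] In the model \eqref{model1}, the function $\rho_r$ is nonincreasing, and
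\[
\inf_{\wt P}\sup_{S\in\mathcal S(\delta)}\E_SL(\wt P)=\max_{S\in\mathcal S(\delta)}\E_SL(\wh P_r)=\rho_r(\delta).
\]
\item[(ii)] In the model \eqref{model2}, let $M>r$ and $\delta>0$. Consider the class of all $\Sigma=I+V\Lambda V^*$, where $V$ is $n\times r$ with orthonormal columns and $\Lambda$ is diagonal with entries at least $\delta$. The minimax risk over this class under $L$ equals the risk of $\wh P_r$ at $\Lambda=\delta I$.
\end{enumerate}
\end{cor}

\begin{rem}
Part (i) says that $\E_SL(\wh P_r)\le\rho_r(g_r)$ for every $S$, and that no smaller function of $g_r$ has this property. As an illustration, \cite[Theorem 3]{CZ} gives $\rho_r(\delta)\le Cr(\delta^2+y)/\delta^4$ with an absolute constant $C$. That bound was proved for signals of rank $r$, and we now see that it holds on all of $\mathcal S(\delta)$. Wedin's theorem gives only $Cr(1+y)/\delta^2$, which is much larger when $y$ and $\delta$ are both large.
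\end{rem}

In the proportional regime the minimax risk is explicit, and the upper bound does not require Gaussian noise. For $y_0>0$, set
\[
a(\delta)=\frac{(\delta^4-y_0)_+}{\delta^2(\delta^2+1)}.
\]

\begin{thm}[General noise]\label{thm:general}
Fix $r$ and $\delta>0$, and let $n\to\infty$ with $y\to y_0\in(0,\infty)$. Then $\rho_r(\delta)\to r(1-a(\delta))$. Suppose further that $X$ has independent entries, not necessarily Gaussian, with
\begin{equation}\label{moments}
\E x_{ij}=0,\qquad\E x_{ij}^2=\frac1n,\qquad\E|\sqrt n\,x_{ij}|^k\le C_k\quad(k\ge3).
\end{equation}
Then, uniformly over the noise distributions with given constants $C_k$,
\begin{equation}\label{generalbound}
\limsup_{n\to\infty}\ \sup_{S\in\mathcal S(\delta)}\E_SL(\wh P_r)\le r\big(1-a(\delta)\big).
\end{equation}
\end{thm}

The function $a$ is the one that centers the limit theorems of \cite{BDW}. In \eqref{generalbound} the signal may have full rank and unbounded norm. Together with Corollary \ref{cor:worst}, the theorem shows that $\wh P_r$ is asymptotically minimax jointly over $\mathcal S(\delta)$ and any class of noise laws satisfying \eqref{moments} that contains the Gaussian one.

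\begin{rem}
Theorem \ref{thm:comp}(i) compares expectations. We do not know whether the principal angles themselves are stochastically ordered. In the model \eqref{model2}, minimaxity holds on every invariant class, but we identify the least favorable spectrum only for the spiked class.
\end{rem}

\subsection{Proof strategy}

The analysis in \cite{BDW} rests on the isotropic local law. It needs isolated outliers and has errors that vanish only as $n\to\infty$, so it cannot give exact inequalities. We instead add the noise gradually, as a matrix Brownian motion started at $S$. The singular values $s_k(t)$ then form an autonomous diffusion, found by Bru \cite{Bru}. Given their paths, the mean overlaps $f_k(t)$ of the singular vectors with a fixed subspace solve
\[
\dot f_k=\sum_{l\ne k}c_{kl}(f_l-f_k),\qquad c_{kl}=\frac{s_k^2+s_l^2}{(s_k^2-s_l^2)^2}.
\]
This is the one-particle case of the eigenvector moment flow of Bourgade and Yau \cite{BY}. That flow is normally used to show convergence to equilibrium. We use its order properties, in three steps.

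First, $c_{kl}$ decreases as either index moves away from the other. We deduce that a decreasing profile $f$ stays decreasing, which orders the posterior mean and proves Theorem \ref{thm:opt} for the model \eqref{model1}. Second, a sample with arbitrary covariance can be built by alternately appending a zero column and adding white noise. Both operations preserve the order, which settles the model \eqref{model2}.

Third, we drive two singular value processes by the same Brownian motion. If all gaps of one start out larger, they remain larger. This kind of monotonicity was used by Tsai \cite{Tsai} for Dyson's model, and we verify it for singular values. Larger gaps mean smaller rates $c_{kl}$, and we show that smaller rates keep more of the mass of $f$ near the top. The last argument is in the spirit of the censoring inequality of Peres and Winkler \cite{PW}.

For Theorem \ref{thm:general}, we write the overlap as the derivative of a sum of extreme eigenvalues and compare such sums by Lindeberg's method. The required derivative bounds come from Stahl's theorem \cite{Stahl}, which Tropp \cite{Tropp} has used in matrix comparison arguments.

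\section{Statistical applications}\label{sec:appl}

\subsection{Confidence bounds for the gap}

Corollary \ref{cor:worst} bounds the risk in terms of $g_r$, which is unknown. Weyl's inequality gives $g_r\ge\wh g_r-2\|X\|$, where the error is of order $1+\sqrt y$. In the direction that matters, the error is in fact of order $n^{-1/2}$.

\begin{pro}\label{pro:gap}
In the model \eqref{model1}, let $k<m$, and let $\zeta$ be a standard Gaussian vector in $\R^2$. Then $\wh g_k$ is stochastically smaller than $\|(g_k,0)+\sqrt{2/n}\,\zeta\|$. In particular, for every $S$ and every $\alpha\in(0,1)$,
\[
\mathbb P_S\Big(g_k\ge\wh g_k-2\sqrt{\log(1/\alpha)/n}\,\Big)\ge1-\alpha.
\]
\end{pro}

This gives a level $\alpha$ test of $d_k=d_{k+1}$ with all other singular values unrestricted. For $r<m$, it also shows that $\rho_r\big((\wh g_r-2\sqrt{\log(1/\alpha)/n})_+\big)$ is an upper confidence bound of level $1-\alpha$ for the risk $\E_SL(\wh P_r)$, where we put $\rho_r(0)=r$. The function $\rho_r$ depends only on $M$, $n$ and $r$, so it can be tabulated by simulation.

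\subsection{Power of MANOVA tests}

In the canonical form of multivariate analysis of variance, $Y$ has independent Gaussian rows with covariance $\Sigma_0$. One also observes an independent central Wishart matrix $W_0$ with scale $\Sigma_0$ and at least $n$ degrees of freedom. An invariant test of $\E Y=0$ depends on the ordered eigenvalues of $Y^*YW_0^{-1}$. Its power depends on the noncentrality parameters, which are the eigenvalues of $\Sigma_0^{-1}(\E Y)^*(\E Y)$. The test is \emph{monotone} if its rejection probability is nondecreasing in each sample eigenvalue.

Das Gupta, Anderson and Mudholkar \cite{DAM} proved monotonicity of the power under a convexity condition, which does not cover the Bartlett--Nanda--Pillai trace test in general. Perlman and Olkin \cite{PO} proved that all monotone tests are unbiased, and left the monotonicity of their power open. Groeneboom and Truax \cite{GT} showed that the approach through the FKG inequality fails. We have not found a solution in the literature. One follows by adapting the order-preserving coupling of Dyson Brownian motions \cite[Section 4.3]{AGZ}.

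\begin{thm}\label{thm:manova}
In the model \eqref{model1}, if $d_k(S)\ge d_k(S')$ for all $k\in[m]$, then $(\wh d_1,\dots,\wh d_m)$ is stochastically larger under $S$ than under $S'$. Consequently, the power of every monotone MANOVA test is nondecreasing in each noncentrality parameter.
\end{thm}

\section{Technical tools and flow representation}\label{sec:tools}

\subsection{Basic notions}

For an $M\times n$ matrix $Y$, let $\sigma(Y)=(\sigma_1,\dots,\sigma_n)$ list the square roots of the eigenvalues of $Y^*Y$ in nonincreasing order. Let $\Pi_k(Y)$ be the spectral projection of $Y^*Y$ at $\sigma_k^2$, \emph{divided by its rank}. Thus $\Tr\Pi_k=1$ and $\sum_k\Pi_k=I$. If $Y$ has a density, then $\Pi_k=\wh{\mathbf v}_k\wh{\mathbf v}_k^*$ for $k\le m$ almost surely. For a symmetric $n\times n$ matrix $A$, we put
\[
w_k(Y,A)=\Tr A\,\Pi_k(Y),\qquad k\in[n].
\]
For $d_1\ge\dots\ge d_m\ge0$, let $D(d)$ be the $M\times n$ matrix with $d$ on its diagonal and zeros elsewhere. When the signal is $D(d)$, we take $P_p$ to be the projection onto the first $p$ coordinates.

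\begin{lem}\label{lem:equiv}
Let $Q$ map $M\times n$ matrices to symmetric $n\times n$ matrices, and suppose that $Q(O_1YO_2^*)=O_2Q(Y)O_2^*$ for all orthogonal $O_1,O_2$. Then
\[
Q(Y)=\sum_{k=1}^nq_k\Pi_k(Y),\qquad q_k=\Tr Q(Y)\Pi_k(Y)=Q(D(d))_{kk},
\]
where $d$ lists the singular values of $Y$. Moreover, $q_k=q_l$ whenever $\sigma_k=\sigma_l$.
\end{lem}

\begin{proof}
Let $O$ be orthogonal and commute with $Y^*Y$. Then $YO^*$ and $Y$ have the same Gram matrix, so $YO^*=O_1Y$ for some orthogonal $O_1$. Hence $OQ(Y)O^*=Q(Y)$. Since this holds for all such $O$, the matrix $Q(Y)$ acts as a scalar on each eigenspace of $Y^*Y$. The singular value decomposition gives the formula for $q_k$.
\end{proof}

All our comparisons use the following standard positivity principle. We call a square matrix \emph{cooperative} if its off-diagonal entries are nonnegative. Inequalities between vectors are coordinatewise.

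\begin{lem}\label{lem:pos}
Let $z$ be a continuous vector-valued function on $[0,T]$, with $z(0)\ge0$ and
\[
\dd z=\big(J(t)z+\phi(t)\big)\d t+\dd\mathfrak l.
\]
Suppose that $J$ is bounded and cooperative, and that $\phi\ge0$ is integrable. Suppose also that $\mathfrak l$ is continuous and of bounded variation, with $\mathbf 1(z_k<0)\,\dd\mathfrak l_k\ge0$ for each $k$. Then $z\ge0$ on $[0,T]$.
\end{lem}

\begin{proof}
Write $z=z^+-z^-$. Since $z_k^-z_k^+=0$ and $J_{kl}\ge0$ for $k\ne l$,
\[
\dd\|z^-\|^2=-2\sum_kz_k^-\,\dd z_k\le2\sum_{k,l}z_k^-J_{kl}z_l^-\,\dd t\le C\|z^-\|^2\,\dd t.
\]
Gronwall's inequality gives $z^-=0$.
\end{proof}

We call $d$ \emph{generic} if $d_1>\dots>d_m>0$. The law of $D(d)+X$ is continuous in $d$ in total variation. Moreover, adding $\varepsilon(m,m-1,\dots,1)$ to the singular values of both signals preserves the hypotheses of Theorems \ref{thm:comp} and \ref{thm:manova}. So it is enough to prove our inequalities between expectations for generic diagonal signals, and then let $\varepsilon\to0$.

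\subsection{The singular value flow}

Fix a generic $d$. Let $Y(t)=D(d)+W(t)$, where the entries of $W$ are independent standard Brownian motions. At time $T=1/n$ we recover \eqref{model1}. Other values of $T$ correspond to other noise variances.

Put $\nu=|M-n|$. We call a matrix \emph{regular} if $\sigma_1>\dots>\sigma_m$ and, in the case $\nu\ge1$, also $\sigma_m>0$. The other matrices form a finite union of submanifolds of codimension at least two. Brownian motion does not hit such a set, so $Y(t)$ is regular for all $t$ almost surely; see also \cite{Bru}.

For a regular matrix, put $s_k=\sigma_k$, with one exception: if $\nu=0$, we give the last singular value a sign, by setting $s_m=\det Y/(\sigma_1\cdots\sigma_{m-1})$. Then $s=(s_1,\dots,s_m)$ and all $\Pi_k$ are smooth functions on the regular matrices. The vector $s$ takes values in the open convex cone
\[
\mathcal C=\{s_1>\dots>s_m>0\}\quad(\nu\ge1),\qquad \mathcal C=\{s_1>\dots>s_{m-1}>|s_m|\}\quad(\nu=0).
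\]
For $k\in[m]$, define
\begin{equation}\label{drift}
b_k(s)=\frac{\nu}{2s_k}+\sum_{l\in[m]\setminus\{k\}}\frac{s_k}{s_k^2-s_l^2},
\end{equation}
where the first term is omitted if $\nu=0$. We put $s_l=0$ for $m<l\le n$. For distinct $k,l\in[n]$ with $k\wedge l\le m$, we define
\begin{equation}\label{rates}
c_{kl}(s)=\frac{s_k^2+s_l^2}{(s_k^2-s_l^2)^2}=\frac1{2(s_k-s_l)^2}+\frac1{2(s_k+s_l)^2},
\end{equation}
and we set $c_{kl}=0$ for all other pairs. The next lemma is known \cite{Bru,BY}. We include its derivation to fix the conventions.

\begin{lem}\label{lem:sde}
There is an $m$-dimensional Brownian motion $B$, in the filtration of $W$, such that $s(t)=s(Y(t))$ satisfies
\begin{equation}\label{sde}
\dd s=\dd B+b(s)\,\dd t,\qquad s(0)=d.
\end{equation}
For each symmetric $A$, the processes $w_k(t)=w_k(Y(t),A)$ satisfy
\begin{equation}\label{wsde}
\dd w_k=\sum_{l=1}^nc_{kl}(s)(w_l-w_k)\,\dd t+\dd N_k,\qquad k\in[n],
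\end{equation}
where the $N_k$ are continuous local martingales with $\langle N_k,B_j\rangle=0$ for all $j$.
\end{lem}

\begin{proof}
Write a regular matrix as $Y=\sum_{k\le m}s_k\wh{\mathbf u}_k\wh{\mathbf v}_k^*$, and complete the $\wh{\mathbf v}_k$ to an orthonormal basis. The gradients $\nabla s_k=\wh{\mathbf u}_k\wh{\mathbf v}_k^*$ are orthonormal. By L\'evy's characterization, $\dd B_k=\langle\nabla s_k,\dd W\rangle$ defines a Brownian motion. Every $\Pi_l$ is locally constant in the directions $\wh{\mathbf u}_k\wh{\mathbf v}_k^*$, which gives the vanishing of the brackets. By It\^o's formula, it remains to compute Laplacians.

Replace $Y$ by $Y+\sqrt\varepsilon G$, where $G$ has independent standard Gaussian entries. Then $Y^*Y$ changes by $\sqrt\varepsilon E+\varepsilon G^*G$, where $E=Y^*G+G^*Y$ and $\E G^*G=MI$. In the basis $(\wh{\mathbf v}_k)$, the entries $E_{kl}$ with $k\le l$ are independent and centered. They have variance $s_k^2+s_l^2$ for $k<l$, and $4s_k^2$ for $k=l$. In particular, $\E[E\Lambda E]$ is diagonal for every diagonal $\Lambda$. Second order perturbation theory for the simple eigenvalue $s_k^2$, $k\le m$, therefore gives
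\[
\tfrac12\Delta(s_k^2)=M+\sum_{l\in[n]\setminus\{k\}}\frac{s_k^2+s_l^2}{s_k^2-s_l^2},\qquad
\tfrac12\Delta\Pi_k=\sum_{l=1}^nc_{kl}\big(\wh{\mathbf v}_l\wh{\mathbf v}_l^*-\Pi_k\big).
\]
Since $\frac12\Delta(s_k^2)=s_k\Delta s_k+1$, the first identity gives $\frac12\Delta s_k=b_k(s)$. When $\nu=0$, this extends to $s_m=0$ by continuity. The rate $c_{kl}$ is the same for all $l>m$, so the second identity gives \eqref{wsde} for $k\le m$. The case $k>m$ follows from $w_{m+1}=\dots=w_n$ and $\sum_kw_k=\Tr A$.
\end{proof}

The drift $b$ is smooth on $\mathcal C$, and $s$ never leaves $\mathcal C$. Hence \eqref{sde} determines $s$ as an adapted functional of $B$ and $d$. In particular, the flows started from two generic points can be driven by the same $B$.

\subsection{Representation of the overlaps}

Fix $p\in[m]$. Given the path $s$, let $f=(f_1,\dots,f_n)$ solve the linear equation
\begin{equation}\label{ode}
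\dot f_k=\sum_{l=1}^nc_{kl}(s(t))(f_l-f_k),\qquad f_k(0)=\mathbf 1(k\le p).
\end{equation}
By symmetry and uniqueness, $\sum_kf_k=p$ and $f_{m+1}=\dots=f_n$ at all times.

\begin{lem}\label{lem:rep}
For each $t$, we have $\E[w_k(Y(t),P_p)\mid B]=f_k(t)$ almost surely. The conditioning is on the whole path of $B$.
\end{lem}

\begin{proof}
Let $\tau$ be the exit time of $s$ from a compact neighborhood of $d$ in $\mathcal C$. It is a stopping time for the filtration of $B$. By \eqref{wsde}, the martingale $N_k(t\wedge\tau)$, started at zero, is bounded on finite time intervals.

Every square integrable functional $\xi$ of $B$ is a constant plus a stochastic integral with respect to $B$. Since $\langle N_k,B_j\rangle=0$, we get $\E[\xi N_k(t\wedge\tau)]=0$. That is, $\E[N_k(t\wedge\tau)\mid B]=0$. The rates and $\tau$ are functionals of $B$. Conditioning \eqref{wsde} on $B$ thus shows that $\E[w(t\wedge\tau)\mid B]$ solves \eqref{ode} stopped at $\tau$, so it equals $f(t\wedge\tau)$. Now let the compact set exhaust $\mathcal C$, and use $0\le w_k\le1$.
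\end{proof}

Finally, on the region $x>x'\ge0$, the function $(x+x')/(x-x')^2$ is decreasing in $x$ and increasing in $x'$. Therefore
\begin{equation}\label{monorates}
c_{j'l'}\le c_{jl}\qquad\text{whenever }j'\le j<l\le l'\text{ and }j\le m.
\end{equation}

\section{Proof of Theorem \ref{thm:opt}}\label{sec:opt}

The theorem will follow once we know that $Y$ has the following property.

\begin{defn}
Let $A$ be a deterministic symmetric matrix. A random matrix $Y$ is \emph{$A$-ordered} if $\E[w_k(Y,A)\mid\sigma(Y)]$ is almost surely nonincreasing in $k\in[n]$.
\end{defn}

\begin{pro}\label{pro:ordered}
In either model, $Y$ is $\varphi(\Gamma)$-ordered for every nondecreasing function $\varphi$.
\end{pro}

We first deduce the theorem.

\begin{proof}[Proof of Theorem \ref{thm:opt}]
On the orbit of $\theta$, each loss equals a constant minus $\Tr\varphi(\Gamma)\wt P$. For $\mathcal E$ we take $\varphi(x)=x$, and for $L$ we take the indicator of a half-line.

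Let $Y_0$ be drawn under $\theta$, and let $A_0=\varphi(\Gamma)$ be the corresponding matrix. With independent Haar orthogonal matrices $O_1,O_2$, put
\[
Y=O_1Y_0O_2^*,\qquad A=O_2A_0O_2^*.
\]
Given $O_1$ and $O_2$, the matrix $Y$ is an observation from the rotated parameter. So \eqref{orbit} amounts to the inequality $\E\Tr A\wt P(Y)\le\E\Tr A\wh P_r(Y)$.

Bayes' formula expresses $Q(Y)=\E[A\mid Y]$ as a ratio of two Haar integrals, and this version of $Q$ satisfies the hypothesis of Lemma \ref{lem:equiv}. Hence $Q(Y)=\sum_kq_k\Pi_k(Y)$, where $q_k=\E[w_k(Y,A)\mid Y]$ is a function of $\sigma(Y)$. Since $\sigma(Y)=\sigma(Y_0)$ and $w_k(Y,A)=w_k(Y_0,A_0)$, we obtain
\[
q_k=\E[w_k(Y_0,A_0)\mid\sigma(Y_0)].
\]
By Proposition \ref{pro:ordered}, the eigenvalues $q_k$ of $Q(Y)$ are nonincreasing in $k$. Ky Fan's maximum principle now gives
\[
\Tr Q(Y)\wt P\le q_1+\dots+q_r=\Tr Q(Y)\wh P_r.
\]
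Taking expectations proves \eqref{orbit}. The supremum of the risk of $\wt P$ over an invariant class is at least its average over any orbit in the class. This gives \eqref{minimax}.
\end{proof}

We prove Proposition \ref{pro:ordered} with the help of two lemmas.

\begin{lem}\label{lem:decreasing}
The solution of \eqref{ode} satisfies $f_1(t)\ge\dots\ge f_n(t)$ for all $t$. Consequently, $D(d)+X$ is $P_p$-ordered for every $d$ and every $p\in[m]$.
\end{lem}

\begin{proof}
Put $h_k=f_k-f_{k+1}$, so that $h_k=0$ for $k>m$. For $k\le m\wedge(n-1)$, equation \eqref{ode} gives
\begin{align*}
\dot h_k={}&-\Big(2c_{k,k+1}+\sum_{l<k}c_{l,k+1}+\sum_{l>k+1}c_{kl}\Big)h_k\\
&+\sum_{l<k}(c_{lk}-c_{l,k+1})(f_l-f_k)+\sum_{l>k+1}(c_{k+1,l}-c_{kl})(f_{k+1}-f_l).
\end{align*}
The differences $f_l-f_k$ and $f_{k+1}-f_l$ in the second line are sums of $h_j$ with $j\ne k$. If $k=m$, the last sum vanishes because $f_{m+1}=\dots=f_n$. All the remaining coefficients in the second line are nonnegative by \eqref{monorates}. So $h$ solves a cooperative linear system with $h(0)\ge0$, and Lemma \ref{lem:pos} gives $h\ge0$.

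The vector $\sigma(Y(T))$ is a functional of $B$. By Lemma \ref{lem:rep}, for generic $d$ and every bounded measurable $\xi\ge0$,
\[
\E\Big[\xi(\sigma(Y))\big(w_k(Y,P_p)-w_{k+1}(Y,P_p)\big)\Big]\ge0,\qquad Y=D(d)+X.
\]
This extends to all $d$ by continuity, and it is the second claim.
\end{proof}

\begin{lem}\label{lem:noise}
Let $S$ be a random $A$-ordered matrix. Let $X$ be independent of $S$, with i.i.d.\ centered Gaussian entries of any variance. Then $S+X$ is $A$-ordered.
\end{lem}

\begin{proof}
We may assume that the variance is positive. Fix $k<n$ and a bounded measurable $\xi\ge0$. For a deterministic matrix $S_0$, put
\[
Q(S_0)=\E\Big[\xi(\sigma(S_0+X))\big(\Pi_k(S_0+X)-\Pi_{k+1}(S_0+X)\big)\Big].
\]
By Lemma \ref{lem:equiv}, $Q(S_0)=\sum_jq_j\Pi_j(S_0)$, where $q_j=Q(D(d))_{jj}$ depends only on the singular values $d$ of $S_0$.

Consider the partial sums $q_1+\dots+q_p=\Tr P_pQ(D(d))$. They are nonnegative for $p\le m$ by Lemma \ref{lem:decreasing}. They vanish at $p=n$, because $\Tr Q=0$. For $m\le p\le n$ they are affine in $p$, because $q_{m+1}=\dots=q_n$. Hence they are all nonnegative.

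Put $\bar w_j=\E[w_j(S,A)\mid\sigma(S)]$, which is nonincreasing in $j$. Summation by parts gives
\[
\E\Tr AQ(S)=\E\sum_{j=1}^nq_j\bar w_j=\E\sum_{p=1}^{n-1}(q_1+\dots+q_p)(\bar w_p-\bar w_{p+1})\ge0.
\]
The left side is the expectation of $\xi\cdot(w_k-w_{k+1})$ evaluated at $S+X$. As $k$ and $\xi$ were arbitrary, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pro:ordered}]
In the model \eqref{model1}, we have $w_k(S,\varphi(\Gamma))=\varphi(\sigma_k(S)^2)$. So the deterministic matrix $S$ is $\varphi(\Gamma)$-ordered, and Lemma \ref{lem:noise} applies.

In the model \eqref{model2}, we may take $\Sigma=\operatorname{diag}(\lambda_1,\dots,\lambda_n)$. Then $\varphi(\Sigma)$ is a multiple of $I$ plus a nonnegative combination of the coordinate projections $P_1,\dots,P_{n-1}$. It is therefore enough to show that $Y$ is $P_p$-ordered for each $p<n$.

Put $\lambda_{n+1}=0$. For $p\le j\le n$, let $Y^{(j)}$ be an $M\times j$ matrix of independent centered Gaussian variables, with variance $\lambda_i-\lambda_{j+1}$ in column $i$. Then $Y^{(n)}$ has the law of $Y$, and
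\begin{equation}\label{build}
Y^{(j+1)}\overset{d}{=}\big[\,Y^{(j)},\,0\,\big]+\sqrt{\lambda_{j+1}-\lambda_{j+2}}\;G,
\end{equation}
where $G$ is an independent standard Gaussian matrix. We show by induction on $j$ that $Y^{(j)}$ is $P_p$-ordered, where $P_p$ is the coordinate projection in $\R^j$.

For $j=p$, the projection is the identity and all weights equal one. Suppose the claim holds for $j$. Let $\varkappa$ be the rank of $Y^{(j)}$, which is a function of its singular values. Appending a zero column does not change $w_1,\dots,w_\varkappa$, and it adds to the kernel one direction that is annihilated by $P_p$. So the common weight of the kernel indices is multiplied by $(j-\varkappa)/(j+1-\varkappa)$, and it is zero if $\varkappa=j$. All weights are nonnegative, hence $[Y^{(j)},0]$ is $P_p$-ordered. Lemma \ref{lem:noise} and \eqref{build} complete the induction.
\end{proof}

\section{Proof of Theorem \ref{thm:comp} and Corollary \ref{cor:worst}}\label{sec:comp}

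\subsection{Comparison of the singular values}

The case $M=n=1$ is trivial, and we exclude it. Let $\mathbf e_1,\dots,\mathbf e_m$ be the standard basis of $\R^m$. Let $\mathcal R$ consist of the vectors $\mathbf e_k\pm\mathbf e_l$ with $k<l$, each with weight $\kappa_\alpha=1$. If $\nu\ge1$, we also include the vectors $\mathbf e_k$, each with weight $\kappa_\alpha=\nu$. Then \eqref{drift} reads
\[
b(s)=\frac12\sum_{\alpha\in\mathcal R}\frac{\kappa_\alpha\,\alpha}{\langle\alpha,s\rangle}.
\]
The set $\mathcal R$ is the system of positive roots of type $B_m$ if $\nu\ge1$, and of type $D_m$ if $\nu=0$. Its simple roots are $\alpha_i=\mathbf e_i-\mathbf e_{i+1}$ for $i<m$, together with
\[
\alpha_m=\mathbf e_m\quad(\nu\ge1),\qquad\alpha_m=\mathbf e_{m-1}+\mathbf e_m\quad(\nu=0).
\]
We use two elementary facts \cite[Sections 1.3 and 1.4]{Hum}. Each $\alpha\in\mathcal R$ is a nonnegative combination of simple roots. The reflection in $\alpha_i$ permutes $\mathcal R\setminus\{\alpha_i\}$. This reflection also preserves the weights, since they depend only on length.

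In the coordinates $\gamma_i=\langle\alpha_i,s\rangle$, the cone $\mathcal C$ is the open positive orthant. We write $\wt b_i(\gamma)=\langle\alpha_i,b(s)\rangle$.

\begin{lem}\label{lem:gaps}
The Jacobian of $\wt b$ is cooperative, and $\wt b_i(\gamma)\le1/\gamma_i$ for $i<m$. Let $s$ and $s'$ solve \eqref{sde} with the same $B$, from generic points $d$ and $d'$ whose gaps satisfy $g_k\ge g_k'$ for all $k\in[m]$. Then
\begin{equation}\label{rootorder}
\langle\alpha,s(t)\rangle\ge\langle\alpha,s'(t)\rangle>0\qquad\text{for all }\alpha\in\mathcal R\text{ and }t\ge0.
\end{equation}
\end{lem}

\begin{proof}
Pair each $\alpha\in\mathcal R$ such that $\langle\alpha,\alpha_i\rangle<0$ with its reflection $\alpha+\omega_\alpha\alpha_i$, where $\omega_\alpha=2|\langle\alpha,\alpha_i\rangle|/\|\alpha_i\|^2$. Apart from $\alpha_i$ itself, these pairs account for all roots in $\mathcal R$ that are not orthogonal to $\alpha_i$. The two members of a pair have opposite inner products with $\alpha_i$. Hence
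\[
\wt b_i(\gamma)=\frac{\kappa_{\alpha_i}\|\alpha_i\|^2}{2\gamma_i}-\frac12\sum_{\alpha:\,\langle\alpha,\alpha_i\rangle<0}\kappa_\alpha|\langle\alpha,\alpha_i\rangle|\Big(\frac1{\langle\alpha,s\rangle}-\frac1{\langle\alpha,s\rangle+\omega_\alpha\gamma_i}\Big).
\]
Each bracket is positive, which gives $\wt b_i\le1/\gamma_i$ for $i<m$. For fixed $\gamma_i$, each bracket is decreasing in $\langle\alpha,s\rangle$, and $\langle\alpha,s\rangle$ is nondecreasing in every $\gamma_j$. So $\partial_j\wt b_i\ge0$ for $j\ne i$.

Put $z=\gamma-\gamma'$. The assumption on the gaps gives $z(0)\ge0$; when $\nu=0$, note that $\gamma_m(0)=g_{m-1}+2g_m$. The Brownian terms cancel in $z$, and
\[
\dot z=J(t)z,\qquad J(t)=\int_0^1\nabla\wt b\big(\gamma'(t)+uz(t)\big)\,\dd u.
\]
The matrix $J(t)$ is cooperative and continuous in $t$. Lemma \ref{lem:pos} gives $z\ge0$, which implies \eqref{rootorder}.
\end{proof}

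\subsection{Comparison of the overlaps}

\begin{proof}[Proof of Theorem \ref{thm:comp}]
We may assume that $S=D(d)$ and $S'=D(d')$, with $d$ and $d'$ generic. We couple the two flows as in Lemma \ref{lem:gaps}.

If $\nu\ge1$, the sample gaps are the coordinates $\gamma_k(T)$. If $\nu=0$, then $\wh g_k=\gamma_k(T)$ for $k\le m-2$, and $\wh g_{m-1}=\min(\gamma_{m-1}(T),\gamma_m(T))$. In both cases, (ii) follows from \eqref{rootorder}.

We turn to (i). Let $c_{kl}$ and $c'_{kl}$ be the rates along $s$ and $s'$. By the second expression in \eqref{rates} and by \eqref{rootorder},
\begin{equation}\label{rateorder}
c_{kl}\le c'_{kl}\qquad\text{for all }k,l\text{ and all times}.
\end{equation}
This includes the indices $l>m$, since these occur only if $\nu\ge1$, and then $\mathbf e_k\in\mathcal R$. Let $f$ and $f'$ be the corresponding solutions of \eqref{ode}. Put
\[
e_j=f_j-f_j',\qquad Z_k=e_1+\dots+e_k,\qquad Z_0=0.
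\]
Then $Z(0)=0$, and $Z_n=0$ at all times. If $n>m$, then also $Z_l=Z_m(n-l)/(n-m)$ for $m\le l\le n$.

Fix $k\le m\wedge(n-1)$. Summing \eqref{ode} over the first $k$ indices gives
\begin{equation}\label{Zdot}
\dot Z_k=-\sum_{j\le k<l}c_{jl}(e_j-e_l)+\phi_k,\qquad\phi_k=\sum_{j\le k<l}(c'_{jl}-c_{jl})(f'_j-f'_l).
\end{equation}
By \eqref{rateorder} and Lemma \ref{lem:decreasing}, we have $\phi_k\ge0$. To treat the first sum, set
\[
\beta_j^+=\sum_{l>k}c_{jl}\quad(j\le k),\qquad\beta_l^-=\sum_{j\le k}c_{jl}\quad(l>k),\qquad\beta_0^+=\beta_{n+1}^-=0.
\]
By \eqref{monorates}, $\beta^+_j$ is nondecreasing in $j$ and $\beta^-_l$ is nonincreasing in $l$. Summation by parts gives
\begin{align*}
-\sum_{j\le k<l}c_{jl}(e_j-e_l)&=-\sum_{j\le k}\beta_j^+e_j+\sum_{l>k}\beta_l^-e_l\\
&=\sum_{j=0}^{k-1}(\beta_{j+1}^+-\beta_j^+)(Z_j-Z_k)+\sum_{l=k+1}^n(\beta_l^--\beta_{l+1}^-)(Z_l-Z_k).
\end{align*}
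All coefficients in the last line are nonnegative, and each $Z_l$ with $l>m$ is a nonnegative multiple of $Z_m$. So \eqref{Zdot} is a cooperative system for $(Z_k)_{k\le m\wedge(n-1)}$ with a nonnegative source term. Lemma \ref{lem:pos} gives $Z\ge0$. Finally, by Lemma \ref{lem:rep},
\[
\E_S\Tr P_p\wh P_q-\E_{S'}\Tr P_p\wh P_q=\E Z_q(T)\ge0.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:worst}]
The only nonzero gap of $S_\delta$ is $g_r=\delta$. Hence every $S\in\mathcal S(\delta)$ has all its gaps at least as large as those of $S_\delta$. Theorem \ref{thm:comp}(i), with $p=q=r$, gives $\E_SL(\wh P_r)\le\rho_r(\delta)$. It also shows that $\rho_r$ is nonincreasing. The class $\mathcal S(\delta)$ is invariant, so Theorem \ref{thm:opt} completes the proof of (i).

For (ii), write $Y=G_1\Lambda^{1/2}V^*+G_0$, where $G_0$ and $G_1$ are independent standard Gaussian matrices and $G_1$ is $M\times r$. Given $G_1$, this is a denoising model. Its signal has rank $r$ and row space equal to the range of $V$, almost surely. By Theorem \ref{thm:comp}(i), the conditional risk of $\wh P_r$ is a fixed nonincreasing function of the $r$ gaps of $G_1\Lambda^{1/2}$. Next,
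\[
G_1\Lambda^{1/2}\overset{d}{=}G_2(\Lambda-\delta I)^{1/2}+\sqrt\delta\,G_3,
\]
with independent standard Gaussian $M\times r$ matrices $G_2$ and $G_3$. Conditionally on $G_2$, apply Theorem \ref{thm:comp}(ii) in dimension $M\times r$, with $S=G_2(\Lambda-\delta I)^{1/2}$ and $S'=0$. Since $M\ne r$, all $r$ gaps are covered. So the gaps of $G_1\Lambda^{1/2}$ are stochastically larger than those of $\sqrt\delta\,G_3$, and the risk of $\wh P_r$ is largest at $\Lambda=\delta I$. Theorem \ref{thm:opt} gives the claim.
\end{proof}

\section{Proof of Theorem \ref{thm:general}}\label{sec:general}

We use two known results.

\begin{lem}[{\cite[Theorems 2.8 and 2.9, Section 3.1]{BGN}}]\label{lem:bgn}
Let $X$ be Gaussian and $S=S_\delta$, with $r$ fixed, $y\to y_0$ and $\delta>y_0^{1/4}$. Then, in probability,
\[
\Tr P_r\wh P_r\to r\,a(\delta),\qquad
\wh g_r\to g_\infty:=\frac{\sqrt{(\delta^2+1)(\delta^2+y_0)}}{\delta}-(1+\sqrt{y_0})>0.
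\]
\end{lem}

\begin{lem}[Stahl \cite{Stahl}]\label{lem:stahl}
Let $A_1,A_2$ be symmetric matrices with $\|A_2\|\le1$. There is a finite positive measure $\mu$ on $[-1,1]$ such that $\Tr\exp(A_1+xA_2)=\int e^{xu}\mu(\dd u)$ for all $x\in\R$.
\end{lem}

Let $K(H)$ denote the sum of the $r$ largest eigenvalues of a symmetric matrix $H$. For an $M\times n$ matrix $Y$, put
\[
\mathcal H(Y)=\begin{pmatrix}0&Y\\Y^*&0\end{pmatrix}.
\]

\begin{lem}\label{lem:kyfan}
Let $X$ satisfy \eqref{moments}, and let $X^G$ have i.i.d.\ $\mathcal N(0,1/n)$ entries. Uniformly over all deterministic symmetric matrices $H_0$,
\[
\big|\E K(H_0+\mathcal H(X))-\E K(H_0+\mathcal H(X^G))\big|\le Cn^{-1/6}\log n,
\]
where $C$ depends only on $r$, the constants $C_k$, and an upper bound for $y$.
\end{lem}

\begin{proof}
Let $H^{[r]}$ be the $r$-th additive compound of $H$. It is the operator induced by $H$ as a derivation on the $r$-th exterior power. It is linear in $H$, and its eigenvalues are the sums of $r$ eigenvalues of $H$ with distinct indices. With $\eta=n^{-1/6}$, put
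\[
\Phi(H)=\eta\log\Tr\exp\big(H^{[r]}/\eta\big).
\]
Since $0\le\Phi-K\le\eta r\log(M+n)$, it suffices to prove the bound for $\Phi$.

Let $E_{ij}$ be the image under $\mathcal H$ of the $(i,j)$ matrix unit. Its nonzero eigenvalues are $1$ and $-1$, both simple. Working in its eigenbasis, we see that
\[
\|E_{ij}^{[r]}\|\le1,\qquad\big(E_{ij}^{[r]}\big)^2\le\big(E_{ij}^2\big)^{[r]}.
\]
Fix $H$, and let $\psi(x)=\Phi(H+xE_{ij})$. By Lemma \ref{lem:stahl}, the quantities $\eta\psi''(x)$ and $\eta^2\psi'''(x)$ are the second and third central moments of a probability measure on $[-1,1]$. Therefore
\begin{equation}\label{selfconc}
0\le\psi''\le\eta^{-1},\qquad|\psi'''|\le2\eta^{-1}\psi'',\qquad\psi''(x)\le e^{2|x-x'|/\eta}\psi''(x').
\end{equation}
Next, let $\Omega$ be the matrix $\exp(H^{[r]}/\eta)$ normalized to have trace one. Duhamel's formula and the weighted arithmetic-geometric mean inequality give
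\[
\eta\,\psi''(0)\le\int_0^1\Tr\Omega^uE_{ij}^{[r]}\Omega^{1-u}E_{ij}^{[r]}\,\dd u\le\Tr\Omega\big(E_{ij}^{[r]}\big)^2.
\]
Since $\sum_{i,j}E_{ij}^2\le(M+n)I$, we obtain, for every $H$,
\begin{equation}\label{sumrule}
\sum_{i,j}\partial_x^2\Phi(H+xE_{ij})\big|_{x=0}\le r(M+n)/\eta.
\end{equation}

Take $X$ and $X^G$ independent. For $u\in[0,1]$, let $X^u$ be the matrix whose entries are chosen independently, from $X$ with probability $u$ and from $X^G$ otherwise. Let $\psi_{ij}(x)$ be the value of $\Phi(H_0+\mathcal H(X^u))$ when the $(i,j)$ entry of $X^u$ is replaced by $x$. Then
\[
\frac{\dd}{\dd u}\E\Phi(H_0+\mathcal H(X^u))=\sum_{i,j}\E\big[\psi_{ij}(x_{ij})-\psi_{ij}(x_{ij}^G)\big].
\]
The function $\psi_{ij}$ is independent of $x_{ij}$ and $x^G_{ij}$, and these two variables have the same first two moments. So the second order Taylor polynomial of $\psi_{ij}$ at zero contributes nothing. By \eqref{selfconc}, the Taylor remainder at $x$ is at most
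\[
C\eta^{-1}|x|^3\psi_{ij}''(0)+\eta^{-1}x^2\mathbf 1(|x|>\eta)
\]
in absolute value. Again by \eqref{selfconc},
\[
\psi_{ij}''(0)\le e^2\psi_{ij}''(x_{ij}^u)+\eta^{-1}\mathbf 1(|x_{ij}^u|>\eta).
\]
By \eqref{moments}, the terms with indicators have expectation $O(n^{-10})$. Applying \eqref{sumrule} at $H=H_0+\mathcal H(X^u)$, we conclude that
\[
\Big|\frac{\dd}{\dd u}\E\Phi(H_0+\mathcal H(X^u))\Big|\le C\eta^{-1}n^{-3/2}\cdot\frac{r(M+n)}\eta+O(n^{-7})\le Cn^{-1/6}.
\]
Integration over $u$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For $\delta>y_0^{1/4}$, the limit of $\rho_r(\delta)$ follows from Lemma \ref{lem:bgn} by bounded convergence. For $\delta\le y_0^{1/4}<\delta'$, Corollary \ref{cor:worst} gives $\rho_r(\delta')\le\rho_r(\delta)\le r$. Letting $n\to\infty$ and then $\delta'\downarrow y_0^{1/4}$ shows that $\rho_r(\delta)\to r$.

The bound \eqref{generalbound} is trivial when $a(\delta)=0$, so let $\delta>y_0^{1/4}$ and $S\in\mathcal S(\delta)$. We take $n$ large enough that $r<m$. Put $H=\mathcal H(Y)$ and $Q=0\oplus P_r$. Let $\Xi$ be the projection onto the leading eigenvectors $(\wh{\mathbf u}_k,\wh{\mathbf v}_k)/\sqrt2$, $k\le r$, of $H$. Then $K(H)=\Tr H\Xi$ and $\Tr Q\Xi=\frac12\Tr P_r\wh P_r$. We claim that, for every $t>0$,
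\begin{equation}\label{sandwich}
\Tr Q\Xi-r\min\Big(\frac t{2\wh g_r},1\Big)\le\frac{K(H)-K(H-tQ)}t\le\Tr Q\Xi.
\end{equation}
The upper bound follows from $K(H-tQ)\ge\Tr(H-tQ)\Xi$. For the lower bound, let $\Xi'$ be any projection of rank $r$, and put $x=\|\Xi-\Xi'\|_F$. Expanding in the eigenbasis of $H$ gives
\[
\Tr H(\Xi-\Xi')\ge\wh g_r\,(r-\Tr\Xi\Xi')=\wh g_rx^2/2.
\]
Also $\Tr Q(\Xi-\Xi')\le\min(\sqrt r\,x,r)$. Hence
\[
\Tr(H-tQ)\Xi'\le K(H)-t\Tr Q\Xi+t\min(\sqrt r\,x,r)-\wh g_rx^2/2.
\]
Maximizing over $\Xi'$ and $x$ proves \eqref{sandwich}.

Write $\E^G$ for expectation under Gaussian noise. We use the upper bound in \eqref{sandwich} for the general noise and the lower bound for the Gaussian noise. We connect the two by Lemma \ref{lem:kyfan}, with $H_0=\mathcal H(S)$ and with $H_0=\mathcal H(S)-tQ$. This gives
\[
\E_S\Tr P_r\wh P_r\ge\E_S^G\Tr P_r\wh P_r-2r\,\E_S^G\min\Big(\frac t{2\wh g_r},1\Big)-\frac{Cn^{-1/6}\log n}t.
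\]
By the two parts of Theorem \ref{thm:comp}, the right side can only decrease when $S$ is replaced by $S_\delta$. Lemma \ref{lem:bgn} then gives
\[
\liminf_{n\to\infty}\ \inf_{S\in\mathcal S(\delta)}\E_S\Tr P_r\wh P_r\ge r\,a(\delta)-\frac{rt}{g_\infty}.
\]
Letting $t\downarrow0$ proves \eqref{generalbound}.
\end{proof}

\section{Proof of Proposition \ref{pro:gap} and Theorem \ref{thm:manova}}\label{sec:applproof}

\begin{proof}[Proof of Proposition \ref{pro:gap}]
By continuity, we may assume that $S=D(d)$ with $d$ generic. The process $\gamma_k=s_k-s_{k+1}$ satisfies
\[
\dd\gamma_k=\sqrt2\,\dd\beta+\wt b_k(\gamma)\,\dd t,
\]
where $\beta=(B_k-B_{k+1})/\sqrt2$ is a standard Brownian motion. Let $\chi$ solve $\dd\chi=\sqrt2\,\dd\beta+\dd t/\chi$ with $\chi(0)=g_k$. Then $\chi/\sqrt2$ is a two-dimensional Bessel process. So $\chi$ stays positive, and $\chi(T)$ has the law of $\|(g_k,0)+\sqrt{2/n}\,\zeta\|$.

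The difference $z=\chi-\gamma_k$ satisfies $z(0)=0$ and
\[
\dot z=-\frac z{\chi\gamma_k}+\Big(\frac1{\gamma_k}-\wt b_k(\gamma)\Big).
\]
The bracket is nonnegative by Lemma \ref{lem:gaps}, so $z\ge0$ by Lemma \ref{lem:pos}. Thus $\wh g_k\le\gamma_k(T)\le\chi(T)$. The confidence bound follows from the triangle inequality and $\mathbb P(\|\zeta\|>x)=e^{-x^2/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:manova}]
We may assume that $d\ge d'$ are generic. We work with the unsigned singular values $\sigma=(\sigma_1,\dots,\sigma_m)$. On the convex set $\{\sigma_1>\dots>\sigma_m\ge0\}$,
\[
\partial_lb_k(\sigma)=\frac{2\sigma_k\sigma_l}{(\sigma_k^2-\sigma_l^2)^2}\ge0\qquad(l\ne k),
\]
so the Jacobian of $b$ is cooperative. If $\nu\ge1$, we drive both flows by the same $B$. Lemma \ref{lem:pos}, applied to $z=\sigma-\sigma'$ as in the proof of Lemma \ref{lem:gaps}, gives $\sigma(T)\ge\sigma'(T)$.

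Now let $\nu=0$. The drift $b_m$ is odd in $s_m$, and the other $b_k$ are even in $s_m$. Tanaka's formula gives
\[
\dd\sigma=\dd\wt B+b(\sigma)\,\dd t+\mathbf e_m\,\dd\mathfrak l,
\]
where $\wt B$ is a Brownian motion and $\mathfrak l$ is nondecreasing and increases only when $\sigma_m=0$. Take two solutions with the same $\wt B$ and with $\sigma(0)\ge\sigma'(0)$. On the set $\{\sigma_m<\sigma_m'\}$ we have $\sigma'_m>0$, so $\dd(\mathfrak l-\mathfrak l')\ge0$ there. Lemma \ref{lem:pos} therefore gives $\sigma\ge\sigma'$ at all times. With equal initial values, this argument proves pathwise uniqueness. By the Yamada--Watanabe theorem, the two flows can then indeed be driven by the same $\wt B$. This proves the first claim.

For the second claim, a linear change of variables reduces $\Sigma_0$ to a multiple of the identity. The noncentrality parameters are then proportional to the $d_k^2$. The matrix $W_0$ is orthogonally invariant and independent of $Y$. So the eigenvalues of $Y^*YW_0^{-1}$ have the same joint law as those of
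\[
W_0^{-1/2}\operatorname{diag}\big(\wh d_1^{\,2},\dots,\wh d_m^{\,2},0,\dots,0\big)W_0^{-1/2}.
\]
For fixed $W_0$, these are nondecreasing in each $\wh d_k$ by the Courant--Fischer theorem. The first claim now gives the monotonicity of the power.
\end{proof}

\end{document}
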